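\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{proposition}[prop]{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\Big[\!\!\Big[#1\Big]\!\!\Big]}

\title{Sharp integral curvature estimates of Ricci shrinkers and Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that on any $n$-dimensional Ricci shrinker the integral of $|Rm|$ over a ball of radius $r$ is at most $Cr^{n-2}$, where $C$ depends only on $n$ and the entropy. This gives the optimal rate of convergence to the asymptotic volume ratio, and a gap: the volume growth is either Euclidean or of order at most $n-2$. The curvature estimate also holds on time slices of non-collapsed closed Ricci flows. In particular, in every dimension the $L^1$ norm of the curvature of a closed Ricci flow stays bounded up to the first singular time.
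\end{abstract}
\tableofcontents

\section{Introduction}
A Ricci shrinker $(M^n,g,f,p)$ consists of a complete Riemannian manifold, a smooth function $f$ with
\begin{equation}\label{1.1}
Ric+\nabla^2f=\frac12g,\qquad R+|\nabla f|^2=f,
\end{equation}
and a minimum point $p$ of $f$. Its entropy $\boldsymbol{\mu}\leq0$ is given by $e^{\boldsymbol{\mu}}=\int(4\pi)^{-n/2}e^{-f}dV$. Every shrinker induces a self-similar Ricci flow, and has $R\geq0$. We assume $n\geq3$ throughout. The curvature radius $r_{Rm}(x,t)$ of a Ricci flow is the supremum of all $s$ such that $|Rm|\leq s^{-2}$ on $B_t(x,s)\times[t-s^2,t]$. On a shrinker it refers to the induced flow. Clearly $|Rm|\leq r_{Rm}^{-2}$.

J. Wang and Y. Wang \cite{WW} studied how integrals of the curvature govern the geometry of a shrinker at infinity. They showed that $\int_MR=\infty$ on every non-compact non-flat shrinker. Their local gap theorem for the volume depends on an upper bound for the growth of $\int_{B(p,r)}R$, which they derived from the $L^{2-\varepsilon}$ estimate of Li-Wang \cite[Corollary 6.24]{LW2}. That estimate comes from Bamler's theory \cite{B3}, which always loses a positive power of $r$. We determine the exact order of growth, with no assumption on the curvature.

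\begin{theorem}\label{t1.1}
For any Ricci shrinker $(M^n,g,f,p)$ with $\boldsymbol{\mu}\geq\boldsymbol{\mu}_0$, any $x\in M$ and any $r>0$,
$$\int_{B(x,r)}|Rm|\,dV\leq\int_{B(x,r)}r_{Rm}^{-2}\,dV\leq C(n,\boldsymbol{\mu}_0)\,r^{n-2}.$$
\end{theorem}

The order $r^{n-2}$ is attained by $S^2\times\R^{n-2}$. On the same example, the estimate $\int_{B(x,r)}|Rm|^q\leq Cr^{n-2q}$ fails for every $q>1$.

Let $\boldsymbol{A}=\lim_{r\to\infty}|B(p,r)|/(\omega_nr^n)$ be the asymptotic volume ratio, which exists by \cite{CLY2}, and let $V(r)$ be the volume of $\{2\sqrt f<r\}$.

\begin{theorem}[\textbf{Volume gap}]\label{t1.2}
Let $(M^n,g,f,p)$ be a Ricci shrinker with $\boldsymbol{\mu}\geq\boldsymbol{\mu}_0$. There is $C=C(n,\boldsymbol{\mu}_0)$ with the following properties.

(1) If $M$ is non-compact, then for $r\geq\sqrt{2(n+2)}$,
$$0\leq V(r)-\boldsymbol{A}\omega_nr^n\leq Cr^{n-2}.$$
In particular, either $\boldsymbol{A}>0$, or $|B(p,r)|\leq Cr^{n-2}$ for all $r\geq1$.

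(2) If $M$ is non-flat and $\boldsymbol{A}>0$, then both $\int_{B(p,r)}R$ and $V(r)-\boldsymbol{A}\omega_nr^n$ are bounded above and below by positive multiples of $r^{n-2}$ for large $r$.

(3) If $M$ is compact, then $|M|\leq C\operatorname{diam}(M)^{n-2}$.
\end{theorem}

For K\"ahler shrinkers, Zhang \cite{Z} proved by equivariant localization that $V(r)$ is eventually a polynomial in $r^2$. His rate that is uniform over all shrinkers with an entropy bound is $V(r)-\boldsymbol{A}\omega_nr^n=O(r^{n-1+\varepsilon})$, see \cite[Section 2]{Z}.

The proof of Theorem \ref{t1.1} does not use self-similarity, and it works for closed Ricci flows. Let $\cN_{x,t}$ be the pointed Nash entropy.

\begin{theorem}\label{t1.3}
Let $(M^n,g(t))$ be a Ricci flow on a closed manifold, defined on $[t_0-2r^2,t_0]$. If $\cN_{x,t_0}(r^2)\geq-Y$, then
$$\int_{B_{t_0}(x,r)}r_{Rm}^{-2}(\cdot,t_0)\,dV_{g(t_0)}\leq C(n,Y)\,r^{n-2}.$$
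\end{theorem}

\begin{theorem}[\textbf{$L^1$ curvature bound}]\label{t1.4}
Let $(M^n,g(t))_{t\in[0,T)}$, $T<\infty$, be a Ricci flow on a closed manifold. Then
$$\sup_{t\in[0,T)}\int_M|Rm|\,dV_{g(t)}<\infty .$$
In particular the volume of $g(t)$ is a Lipschitz function on $[0,T)$. Moreover there is $C$ such that $|\{r_{Rm}(\cdot,t)\leq s\}|_{g(t)}\leq Cs^2$ for all $s>0$ and $t\in[T/2,T)$.
\end{theorem}

Bamler \cite{B3} proved such estimates with $r_{Rm}^{-2+\varepsilon}$ in place of $r_{Rm}^{-2}$. The $L^1$ bound was obtained for Type I flows by Gianniotis \cite{G} and Gianniotis-Leskas \cite{GL}. For closed flows of dimension at most four it is due to Fang-Li \cite{FL}, who deduced Perelman's bounded diameter conjecture in dimension three. To our knowledge, Theorems \ref{t1.1}, \ref{t1.3} and \ref{t1.4} are new for $n\geq5$. The cited proofs of the sharp bound use neck regions, in the spirit of Naber-Valtorta \cite{NV}, Jiang-Naber \cite{JN} and Cheeger-Jiang-Naber \cite{CJN}, and \cite{FL} also uses a \L ojasiewicz inequality. We use neither.

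Our method is to put a probability measure on the final time slice and let it evolve by the conjugate heat equation, with density $e^{-\varphi}$ at backward time $\tau$. By Perelman's $\mathcal F$-monotonicity \cite{P}, its Shannon entropy grows at least at the rate $\frac12\int|\Theta|^2e^{-\varphi}$ in $\log\tau$, where $\Theta=2\tau(Ric+\nabla^2\varphi)$. We show that $|\Theta|^2\geq2$ on average for the mass that started at curvature radius below $\sqrt\tau$, up to errors summable over all scales. So that mass spreads in at least two directions, and the theorems follow from the Gibbs variational principle. The tensor $\Theta$ is analysed through a covariance formula whose Euclidean form is familiar in estimation theory, cf.\ \cite{GSV}. Section \ref{sec3} shows that there is a definite surplus unless the flow is close to $S^2\times\R^{n-2}$ or $\mathbb{RP}^2\times\R^{n-2}$. Section \ref{sec4} treats these cylinders, where the constant $2$ is attained.

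\section{Entropy of averaged heat kernels}\label{sec2}
In Sections \ref{sec2}--\ref{sec5}, $(M^n,g(t))_{t\in[-2,0]}$ is either a closed Ricci flow, or a piece of the flow induced by a shrinker, translated and rescaled so that $0$ is a regular time. We write $\tau=-t$ and $\Box=\partial_t-\Delta$. In both cases $R\geq-n/2$ for $\tau\leq1$. Unless stated otherwise, integrals are taken at time $-\tau$, and $c,C$ are positive constants depending only on $n$.

For $x\in M$, write the heat kernel as $K_x=K(x,0;\cdot,-\tau)=(4\pi\tau)^{-n/2}e^{-f_x}$, and put $d\nu_x=K_xdV$,
$$\cN_x(\tau)=\int f_x\,d\nu_x-\frac n2,\qquad \cW_x=(\tau\cN_x)',\qquad D_x=2\tau(Ric+\nabla^2f_x)-g.$$
First we recall the known facts that we need. For closed flows they are due to Perelman \cite{P}, Hein-Naber \cite{HN} and Bamler \cite{B1,B2,B3}. For shrinkers they are due to Li-Wang \cite{LW,LW2}.

\begin{lemma}[\cite{B1}, {\cite[Sections 3--5]{LW2}}]\label{l2.1}
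There is $\varepsilon_0=\varepsilon_0(n)>0$ such that the following hold for $\tau\leq1$.

(1) $\cN_x$ and $\cW_x$ are non-increasing, tend to $0$ as $\tau\to0$, and
$$\int_{\tau_1}^{\tau_2}\!\!\int|D_x|^2d\nu_x\frac{d\tau}\tau\leq2\big(\cW_x(\tau_1)-\cW_x(\tau_2)\big).$$
The function $x\mapsto\cN_x(1)$ is $C$-Lipschitz for $g(0)$. On a shrinker, $\cN_x\geq\boldsymbol{\mu}$.

(2) There are centers $z_x=z_x(\tau)\in M$ with $\nu_x\{d(z_x,\cdot)\geq s\sqrt\tau\}\leq Ce^{-s^2/C}$ for all $s>0$, and $d(z_x,z_{x'})\leq d_{g(0)}(x,x')+C$.

(3) If $\cN_x(r^2)\geq-\varepsilon_0$ with $r\leq1$, then $r_{Rm}(x,0)\geq\varepsilon_0r$.

(4) $\int R\,d\nu_x\leq R(x,0)$, and $\int K(x,0;y,-\tau)\,dV_{g(0)}(x)\leq e^{n\tau/2}$.

(5) For $\tau\leq\frac12$, every ball of radius $s\geq1$ has volume at most $Ce^{Cs^2}$.
\end{lemma}

We choose the centers measurably in $x$, for instance from a countable dense set. Note that (1) implies $\cW_x(\tau)\geq2\cN_x(1)$ for $\tau\leq\frac12$. We define
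$$r_x=\sup\{r\in(0,1]:\ \cN_x(r^2)\geq-\varepsilon_0\},\qquad\text{so that}\qquad r_{Rm}(x,0)\geq\varepsilon_0r_x .$$

\begin{lemma}[{\cite{B2}, \cite[Section 2 and Theorem 15.50]{B3}, \cite[Section 6]{LW2}}]\label{l2.2}
Consider flows of the above two kinds on $[-T_i,0]$, $T_i\to\infty$, with base points $x_i$ such that $\cN_{x_i}(\tau)\to\cN_\infty\in\R$ for every $\tau>0$. Then a subsequence converges to a metric soliton of entropy $\cN_\infty$. Its slice $X$ at time $-1$ is the completion of a connected Riemannian $n$-manifold $(\cR,g_\infty)$, and $X\setminus\cR$ has Minkowski dimension at most $n-4$. On $\cR$ we have $Ric+\nabla^2f_\infty=\frac12g_\infty$, and $d\nu_\infty=(4\pi)^{-n/2}e^{-f_\infty}dV$ is a probability measure. The flows and the functions $f_{x_i}$ converge smoothly on compact subsets of the regular part. If $\cR$ carries $k$ independent parallel vector fields, then the soliton splits off $\R^k$.
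\end{lemma}

For the last assertion, note that a parallel field $E$ is the gradient of $2\langle E,\nabla f_\infty\rangle$.

Now fix a probability measure $d\sigma=\psi\,dV_{g(0)}$, with $\psi$ bounded and compactly supported. Put
$$v=e^{-\varphi}=\int K_x\,d\sigma(x),\qquad\Theta=2\tau(Ric+\nabla^2\varphi),$$
$$H(\tau)=-\int v\log v,\qquad H^*=\sup_{0<\tau\leq1/2}H(\tau),\qquad H(\sigma)=-\int\psi\log\psi\,dV_{g(0)} .$$
We write $v(U)=\int_Uv$. Let $p_x=K_x/v$, so that $\int p_x\,d\sigma(x)=1$ at every point. For a family of tensors $w_x$ let $\overline w=\int w_xp_x\,d\sigma(x)$. Set
$$\xi_x=\nabla\log p_x=\nabla\varphi-\nabla f_x,\qquad\Pi=2\tau\,\overline{\xi\otimes\xi},\qquad e=\overline{|D|^2}.$$
Then $\overline\xi=0$. Differentiating this identity gives $\overline{\nabla\xi}+\overline{\xi\otimes\xi}=0$. Hence
\begin{equation}\label{2.1}
2\tau\nabla\xi_x=\Theta-g-D_x,\qquad\Theta=g+\overline D-\Pi .
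\end{equation}

\begin{remark}\label{r2.3}
On a non-compact shrinker, integrations by parts are justified as follows. By \cite[(2.11)--(2.15)]{LW2} there are compactly supported cut-off functions which exhaust $M$, have gradients tending to zero, and have bounded time derivative and Laplacian on compact time intervals. By \cite[Lemmas A.1 and A.3]{LW2}, $|Ric|^2+|\nabla^2f_x|^2+|\nabla f_x|^4$ is integrable against $d\nu_xd\tau$ on compact intervals of $\tau>0$, uniformly for $x\in\operatorname{supp}\sigma$. By (\ref{2.1}) and Jensen's inequality, $(|Ric|^2+|\nabla^2\varphi|^2+|\nabla\varphi|^4)v$ is then integrable. So is $|\varphi|v$, since $v$ is bounded and Lemma \ref{l2.1}(2),(5) hold. Hence all cut-off errors below tend to zero after integration in time.
\end{remark}

The quantity that we estimate from both sides is
\begin{equation}\label{2.2}
J=\frac56|\Theta|^2+\frac\tau3\Big(R+\frac n2+|\nabla\varphi|^2\Big)\geq0 .
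\end{equation}

\begin{proposition}\label{p2.4}
$\displaystyle\frac12\int_0^{1/2}\!\!\int Jv\,\frac{d\tau}\tau\leq H^*-H(\sigma)+C.$
\end{proposition}
\begin{proof}
Let $\Box^*=\partial_\tau-\Delta+R$. We have the pointwise identities \cite{P}
$$\Box^*(-v\log v)=(R+|\nabla\varphi|^2)v,\qquad\Box^*\big((2\Delta\varphi-|\nabla\varphi|^2+R)v\big)=-\frac{|\Theta|^2v}{2\tau^2}.$$
So $F=\int(R+|\nabla\varphi|^2)v\geq-\frac n2$ satisfies $H'=F$ and $F'=-\frac1{2\tau^2}\int|\Theta|^2v$. Jensen's inequality for $s\log s$ and Lemma \ref{l2.1}(4) give $H(\tau)\geq H(\sigma)-n\tau/2$. Therefore
$$\int_0^{1/2}\Big(F+\frac n2\Big)d\tau\leq H^*-H(\sigma)+\frac n4 .$$
Moreover $F(\tau)+\frac n2\geq\int_\tau^{1/2}(-F')$. By Fubini's theorem, $\frac12\int_0^{1/2}\!\int|\Theta|^2v\,\frac{d\tau}{\tau}$ has the same upper bound. Add the two estimates with weights $\frac16$ and $\frac56$.
\end{proof}

\section{Rigidity of almost self-similar points}\label{sec3}
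\begin{definition}\label{d3.1}
A point $x$ is $\varepsilon$-cylindrical at scale $\tau$ if the following holds after rescaling $\tau$ to $1$. There is an embedding of $\Sigma\times B^{n-2}(\varepsilon^{-1})$ into $M$, with $\Sigma=S^2$ or $\mathbb{RP}^2$, under which the flow for $-t\in[\varepsilon,\varepsilon^{-1}]$ is $\varepsilon$-close in $C^{[1/\varepsilon]}$ to the round cylinder of scalar curvature $1/|t|$. At $t=-1$, the function $f_x$ is $\varepsilon$-close in the same sense to the normalized potential $|y|^2/4+const$, where $y\in\R^{n-2}$.
\end{definition}

In this case $z_x$ lies within distance $C\sqrt\tau$ of $\Sigma\times\{0\}$, provided $\varepsilon\leq c$. We will use the following lower bound for $J$:
\begin{equation}\label{3.1}
\Gamma=\min\Big\{\frac56|\Theta|^2,\ 2+\frac56\big(|\Theta|-\sqrt2\big)_+^2\Big\}+\frac\tau6|\nabla\varphi|^2 .
\end{equation}
Note that $J\geq\Gamma\geq c(|\Theta|^2+\tau|\nabla\varphi|^2)$, and that $\Gamma>2.08$ wherever $|\Theta|^2\geq3$.

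\begin{proposition}\label{p3.2}
For all $Y,\varepsilon>0$ there is $\eta=\eta(n,Y,\varepsilon)\in(0,\frac12)$, independent of $\sigma$, with the following property. Suppose that $\cN_x(1)\geq-Y$, that $r_x^2<\tau\leq\eta^2$, and that
\begin{equation}\label{3.2}
\cW_x(\eta\tau)-\cW_x(\tau/\eta)\leq\eta,\qquad\int e\,d\nu_x\leq\eta\quad\text{at time }-\tau .
\end{equation}
Then either $\int\Gamma\,d\nu_x\geq2+\frac1{20}$ at time $-\tau$, or $x$ is $\varepsilon$-cylindrical at scale $\tau$.
\end{proposition}
\begin{proof}
Take counterexamples $x_i,\sigma_i,\tau_i$ with $\eta_i\to0$, and rescale $\tau_i$ to $1$. We have $\cN_{x_i}(\tau)=\tau^{-1}\int_0^\tau\cW_{x_i}$. The function $\cW_{x_i}$ is bounded on $(0,\eta_i^{-1}]$ and almost constant on $[\eta_i,\eta_i^{-1}]$. So Lemma \ref{l2.2} applies to a subsequence, with $\cN_\infty\leq-\varepsilon_0$. Let $\cH$ be the space of parallel vector fields on $\cR$.

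If $\dim\cH\geq n-2$, then $X$ splits off $\R^{n-2}$. Its singular set has dimension at most $n-4$, so it is empty. Thus $X=\Sigma\times\R^{n-2}$ for a complete $2$-dimensional shrinker $\Sigma$, which is not flat since $\cN_\infty<0$. Hence $x_i$ is $\varepsilon$-cylindrical for large $i$, a contradiction.

So $\dim\cH\leq n-3$. Choose connected smooth domains $U\Subset U'\Subset\cR$ such that $\nu_\infty(U)>0.99$ and every parallel field on $U$ lies in $\cH$. Write $E^\perp$ for the pointwise component of a vector field $E$ orthogonal to $\cH$. By the Poincar\'e inequality,
\begin{equation}\label{3.3}
\int_U|E^\perp|^2\leq C_U\int_U|\nabla E|^2 .
\end{equation}
We pull everything back to $U'$ and often drop the index $i$. In the rest of this proof, constants may depend on $U'$. The kernels $K_{x_i}$ are uniformly positive on $U'$, so our assumptions give
$$\int_{U'}\big(|\Theta|^2+|\nabla\varphi|^2\big)\leq C,\qquad\int_{U'}e\to0 .$$
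By (\ref{2.1}), $\int_{U'}\overline{|\nabla\xi|^2}\leq C$. For a cut-off function $\zeta$ and each $x$, we have $\int\zeta^4|\xi_x|^4p_x=-\int p_x\dv(\zeta^4|\xi_x|^2\xi_x)$. Young's inequality gives $\int\zeta^4|\xi_x|^4p_x\leq C\int(\zeta^4|\nabla\xi_x|^2+|\nabla\zeta|^4)p_x$. Hence
\begin{equation}\label{3.4}
\int_U\overline{|\xi|^4}\leq C .
\end{equation}
Put $u_x=f_{x_i}-f_x$ and $h=\varphi-f_{x_i}$. Then $\xi_x=\nabla u_x+\nabla h$ and $2\nabla^2u_x=D_{x_i}-D_x$. So $\int_U|\nabla h|^2\leq C$, and $\int_U\overline{|\nabla^2u|^2}\leq\epsilon_i$ for some positive $\epsilon_i\to0$.

\textbf{Claim.} For each $\Lambda>0$, with $U_i=U\cap\{|\nabla h|\leq\Lambda\}$, we have $\int_{U_i}\overline{|(\nabla u)^\perp|^2}\to0$.

Suppose not. Comparing integrals with respect to $\sigma_i$, we find along a subsequence points $x_i'$ and positive multiples $q_i$ of $p_{x_i'}$ such that, with $u=u_{x_i'}$ and $\xi=\xi_{x_i'}=\nabla\log q_i$,
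$$\int_U\big(1+|\xi|^4+\epsilon_i^{-1}|\nabla^2u|^2\big)q_i=1,\qquad\int_{U_i}|(\nabla u)^\perp|^2q_i\geq c>0 .$$
The functions $\sqrt{q_i}$ are bounded in $W^{1,2}(U)$. By Rellich's theorem the $q_i$ are uniformly integrable. Fix a smooth $\omega:\R\to[0,1]$ which is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$, and let
$$E_i=\omega\big(N^{-1}\log q_i\big)\frac{\nabla u}{1+|\nabla u|^2}.$$
Then $|E_i|\leq1$ and $|\nabla E_i|\leq Ce^N\sqrt{q_i}\,|\nabla^2u|+CN^{-1}(1+|\nabla h|)$. If $N=N_i\to\infty$ slowly enough, (\ref{3.3}) gives $E_i^\perp\to0$ in $L^2(U)$. The set $U\cap\{q_i<e^{-N_i}\}$ has $q_i$-mass tending to zero. By uniform integrability, $(\nabla u)^\perp/(1+|\nabla u|^2)\to0$ in $q_i$-measure. Since $\int_{U_i}|\nabla u|^4q_i$ is bounded, we get $\int_{U_i}|(\nabla u)^\perp|^2q_i\to0$. This contradiction proves the claim.

Since $\overline\xi=0$, we have $\xi_x=\nabla u_x-\overline{\nabla u}$. So the trace of $\Pi$ over $\cH^\perp$ is at most $2\overline{|(\nabla u)^\perp|^2}$. As $|U\setminus U_i|\leq C\Lambda^{-2}$, this trace tends to zero in measure on $U$. By (\ref{2.1}), the trace of $\Theta$ over $\cH^\perp$ tends in measure to $n-\dim\cH\geq3$. Hence $(3-|\Theta|^2)_+\to0$ in measure, and
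$$\liminf\int\Gamma\,d\nu_{x_i}\geq2.08\cdot0.99>2+\tfrac1{20}.$$
This contradicts the choice of $x_i$.
\end{proof}

\section{Curvature estimates on the cylindrical region}\label{sec4}
Let $\delta>0$ be small and $L\geq1$ be large. Both will be fixed at the end of this section, depending only on $n$. The constants $c,C$ do not depend on them.

Where $\tau Rm$ is close to the curvature tensor of a cylinder $S^2\times\R^{n-2}$ of scalar curvature $1$, let $P$ be the projection onto the two largest eigendirections of $Ric$. Let $P^\perp=g-P$, and let $\fc(P)$ be the curvature tensor of that cylinder with sphere directions $P$. Put
$$Z=\tau Rm-\fc(P),\qquad a^2=|Z|^2+\tau^3|\nabla Rm|^2,\qquad a_2=\tau^2|\nabla^2Rm| .$$
Then $\tau|\nabla P|^2\leq Ca^2$. The cylindrical region is the open set $\cC\subset M\times(0,1)$ of all $(y,\tau)$ where $P$ is defined and $a+a_2<\delta$. On it $\tau|Ric|\leq1$ and $\tau R\geq\frac12$.

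Let $\varrho$ be the distance to the complement of $\cC$ in $M\times(0,2)$, for the metric $\tau^{-1}g(-\tau)+\tau^{-2}d\tau^2$. Define
$$\chi=\min\{1,\varrho/L\}^2,\qquad\Omega=\{\varrho>L\},\qquad\Phi(\tau)=\int\chi\,\tau|\nabla\varphi|^2v .$$
We use the same letters for the time slices of $\cC$ and $\Omega$. The derivatives of $\chi$ vanish almost everywhere outside $\cC\setminus\Omega$, and
\begin{equation}\label{4.1}
\tau|\nabla\chi|^2\leq4L^{-2}\chi,\qquad\tau|\partial_t\chi|\leq2L^{-1}.
\end{equation}
Fix $0<\tau_1<\tau_0<\varepsilon$, with $\varepsilon$ to be chosen, and abbreviate $[\![\,\cdot\,]\!]=\int_{\tau_1}^{\tau_0}(\cdot)\,\frac{d\tau}\tau$.

For symmetric tensors put $Rm(B,B')=R_{ikjl}B^{ij}B'^{kl}$, with the sign for which $Rm(g,g)=R$. The three invariant first order deviations from the cylinder are
$$k=\tau Rm(P,P)-1,\qquad m=\tau Rm(P,P^\perp),\qquad s=\tau Rm(P^\perp,P^\perp).$$
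On $\cC$ we have $\tau R=1+k+2m+s$ and $\langle\Theta,P\rangle=2(1+k+m)+2\tau\langle\nabla^2\varphi,P\rangle$. Since $|\Theta|^2=2\langle\Theta,P\rangle-2+|\Theta-P|^2$, this gives
$$J\geq2+\ell+\frac56|\Theta-P|^2+\frac\tau3|\nabla\varphi|^2,\qquad\ell:=\frac{11}3k+4m+\frac13s+\frac{10}3\tau\langle\nabla^2\varphi,P\rangle .$$
Use this for $\chi J$, and use $J\geq\Gamma$ for $(1-\chi)J$. As $|P|=\sqrt2$, we obtain everywhere
\begin{equation}\label{4.2}
J\geq\chi\ell+\frac16\chi\tau|\nabla\varphi|^2+\max\{\Gamma,2\chi\}.
\end{equation}
The term $\ell$ is linear in the deviation from the cylinder, so it need not be absolutely summable over scales. The next lemma shows that it is a derivative, up to quadratic terms.

\begin{lemma}\label{l4.1}
With $Q=\int\chi a^2v$ and $Q_2=\int\chi a_2^2v$, we have
\begin{align}
\av{\int\chi\ell v}&\geq-\frac1{20}[\![\Phi]\!]-C[\![Q]\!]-C(\delta+L^{-2})[\![v(\cC\setminus\Omega)+\Phi]\!]-C,\label{4.3}\\
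[\![Q_2]\!]&\leq C[\![Q]\!]+C\delta[\![v(\cC\setminus\Omega)+\Phi]\!]+C.\label{4.4}
\end{align}
\end{lemma}
\begin{proof}
For a smooth function $q$ near the closure of $\cC$,
$$\frac d{dt}\int\chi qv=\int\big(\chi\Box q+q\,\partial_t\chi-\langle\nabla\chi,\nabla q\rangle-q\langle\nabla\chi,\nabla\varphi\rangle\big)v .$$
If $|q|+\sqrt\tau|\nabla q|\leq C\delta$ on $\cC$, then (\ref{4.1}) gives
\begin{equation}\label{4.5}
\Big|\av{\int\chi\,\tau(\Box q)\,v}\Big|\leq C+C\delta[\![v(\cC\setminus\Omega)+\Phi]\!].
\end{equation}
The function $q=\tau^3|\nabla Rm|^2$ satisfies $\tau\Box q\leq-2a_2^2+Ca^2$ on $\cC$. This proves (\ref{4.4}).

Next we show that
\begin{equation}\label{4.6}
\tau\Box k=k+O(a^2),\qquad\tau\Box s=-s+O(a^2).
\end{equation}
In an evolving orthonormal frame, $\Box Rm=\mathcal Q(Rm)$, where
$$\mathcal Q(Rm)_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.$$
Write $\fc=\fc(P)$, so that $\mathcal Q(\fc)=\fc$. For a smooth $O(n)$-invariant function $G$ of $\tau Rm$, it follows that
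$$\tau\Box G=dG_\fc\big(d\mathcal Q_\fc(Z)-Z\big)+O(a^2).$$
The variation of $P$ is off-diagonal with respect to $P\oplus P^\perp$. Hence $dk_\fc(Z')=Z'(P,P)$ and $ds_\fc(Z')=Z'(P^\perp,P^\perp)$. In an adapted frame the only non-zero component of $\fc$, up to symmetries, is $\fc_{1212}=\frac12$. The formula for $\mathcal Q$ gives $d\mathcal Q_\fc(Z)_{1212}=2Z_{1212}$, and $d\mathcal Q_\fc(Z)_{\alpha\beta\alpha\beta}=0$ for $\alpha,\beta>2$. This proves (\ref{4.6}). By (\ref{4.5}), the terms $k$ and $s$ in $\ell$ are bounded as in (\ref{4.3}).

For $m$ we use the divergence formula of Walczak \cite{Wa}. Let $E^i=P^{jk}\nabla_jP^i_k-P^{ik}\nabla^jP_{jk}$. By the Ricci identity,
$$\dv E=P^{jk}[\nabla_i,\nabla_j]P^i_k+O(|\nabla P|^2)=\langle Ric,P\rangle-Rm(P,P)+O(|\nabla P|^2).$$
So $m=\tau\dv E+O(a^2)$, and $\sqrt\tau|E|\leq Ca$. Finally,
\begin{align*}
\int\chi(\dv E)v&=\int\big(\chi\langle E,\nabla\varphi\rangle-\langle E,\nabla\chi\rangle\big)v,\\
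\int\chi\langle\nabla^2\varphi,P\rangle v&=\int\big(\chi|P\nabla\varphi|^2-\chi\langle\dv P,\nabla\varphi\rangle-P(\nabla\chi,\nabla\varphi)\big)v .
\end{align*}
By (\ref{4.1}) and Young's inequality, these two terms contribute at least $-\frac1{20}\Phi-CQ-CL^{-2}v(\cC\setminus\Omega)$ to $\int\chi\ell v$.
\end{proof}

It remains to bound $Q$ and $v(\cC\setminus\Omega)$. One approximate soliton potential does not control $a$, but $n-1$ potentials in general position do.

\begin{lemma}\label{l4.2}
Let $\mathcal K$ be a compact set of affinely independent tuples $(y_0,\dots,y_{n-2})$ in $\R^{n-2}$, and let $\vartheta>0$. There are $\varepsilon',C'>0$, depending on $n,\mathcal K,\vartheta$, with the following property. Let $g$ be a metric on $U=\Sigma\times B^{n-2}(2)$ which is $\varepsilon'$-close in $C^{[1/\varepsilon']}$ to the cylinder of scalar curvature $1$. Let $f_\alpha$ be equally close to $|y-y_\alpha|^2/4+const$, where $(y_\alpha)\in\mathcal K$. Then, with $\tau=1$ and $D_\alpha=2Ric+2\nabla^2f_\alpha-g$,
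$$\int_Ua^2\leq\vartheta\int_Ua_2^2+C'\sum_{\alpha=0}^{n-2}\int_U|D_\alpha|^2 .$$
\end{lemma}
\begin{proof}
Otherwise there is a sequence converging smoothly to the model such that $\lambda^2=\int_Ua^2\to0$ is positive, $\int_Ua_2^2\leq\lambda^2/\vartheta$, and $\|D_\alpha\|_{L^2}=o(\lambda)$. We omit the index of the sequence. By Rellich's theorem we may assume $Z/\lambda\to\zeta$ and $\nabla Rm/\lambda\to\Xi$ in $L^2(U)$, where $\int(|\zeta|^2+|\Xi|^2)=1$. We will show that $\zeta=0$ and $\Xi=0$.

Let $u_\alpha=f_\alpha-f_0$ for $\alpha\geq1$. Then $\|\nabla^2u_\alpha\|_{L^2}=o(\lambda)$, and the gradients $\nabla u_\alpha$ converge to a basis of $\R^{n-2}$. By the Ricci identity, $\lambda^{-1}Rm(\cdot,\cdot,\cdot,\nabla u_\alpha)\to0$ in $H^{-1}$. We take a trace and invert $Ric$ on the image of $P$, and get
\begin{equation}\label{4.7}
\lambda^{-1}P\nabla u_\alpha\to0\quad\text{in }H^{-1}.
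\end{equation}
Hence $\zeta$ vanishes whenever one argument lies in $\R^{n-2}$. That is, $\zeta=w\,\fc$ for a function $w$. Differentiating (\ref{4.7}) shows that $\lambda^{-1}(\nabla P)\nabla u_\alpha\to0$ in distributions. Since $\nabla P$ is symmetric and off-diagonal, $\nabla P/\lambda\to0$ weakly. Therefore $\Xi=\nabla\zeta=dw\otimes\fc$. By the second Bianchi identity, $w$ is a function on $\Sigma$ alone.

The contracted Bianchi identity gives $\nabla R=2Ric(\nabla f_0)-\dv D_0+\nabla\tr D_0$. We differentiate once more and obtain, in distributions,
$$\nabla^2R=2(\nabla Ric)(\nabla f_0)+Ric\,(g-2Ric)+o(\lambda).$$
Now divide by $\lambda$. We have $(R-1)/\lambda\to w$ and $(Ric-\frac12P)/\lambda\to\frac12wP$. The first term on the right tends to $dw\otimes P\nabla f_0$, which is zero on the model. So $\nabla^2w=-\frac12w\,g_\Sigma$. If $\Sigma=\mathbb{RP}^2$, this forces $w=0$. If $\Sigma=S^2$, then $w$ is a first spherical harmonic.

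In the latter case, consider the level sets of $u=(u_1,\dots,u_{n-2})$ near $\Sigma\times\{0\}$. They converge smoothly to round spheres. Their second fundamental forms are $O(|\nabla^2u|)$, and their tangent planes make an angle $O(|P\nabla u|)$ with $P$. Since $P\nabla u$ is bounded in $C^1$, (\ref{4.7}) shows that $|P\nabla u|^2=o(\lambda)$ in $L^1_{loc}$. By the Gauss equation, the Gauss curvature $\kappa$ of the level sets satisfies $(2\kappa-1)/\lambda\to w$ in $L^1_{loc}$. By the co-area formula we can pick level sets $\Sigma'$ on which this convergence holds in $L^1$.

By uniformization, the conformal vector fields of $\Sigma'$ form a $6$-dimensional space. By elliptic estimates they converge smoothly to those of the round sphere. Choose conformal fields $E\to\nabla w$. The Kazdan-Warner identity $\int_{\Sigma'}E(\kappa)=0$, in the form of \cite{BE}, gives $\int_{\Sigma'}(2\kappa-1)\dv E=0$. In the limit $\int_\Sigma w\Delta w=0$. So $w=0$ in this case too.
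\end{proof}

For each $\tau\leq\tau_0$, let $M_{cyl}=M_{cyl}(\tau)$ be a measurable set of points which are $\varepsilon$-cylindrical at scale $\tau$. Put
$$\beta(\tau)=\int_{M\setminus M_{cyl}}\nu_x(\cC)\,d\sigma(x).$$

\begin{lemma}\label{l4.3}
Let $\vartheta>0$. If $\varepsilon\leq\varepsilon(n,\delta,L,\vartheta)$, then for every $\tau\leq\tau_0$,
\begin{align}
v(\cC\setminus\Omega)&\leq2\beta+\Phi,\label{4.8}\\
\int_{M_{cyl}}\nu_x(M\setminus\Omega)\,d\sigma&\leq\frac1{100}(\beta+\Phi),\label{4.9}\\
Q&\leq C\delta^2(\beta+\Phi)+C\vartheta Q_2+C(n,\vartheta)\int ev .\label{4.10}
\end{align}
\end{lemma}
\begin{proof}
Rescale $\tau$ to $1$. Let $\rho=\rho(n)$ be a large constant, chosen below. Let $\hat\sigma$ be the image of $\sigma|_{M_{cyl}}$ under $x\mapsto z_x$. For small $\varepsilon$, Definition \ref{d3.1} shows that $B(z_x,2\rho)\subset\Omega$ for all $x\in M_{cyl}$. Define
$$S'=\Big\{y\in\Omega:\ \hat\sigma(B(y,3\rho))\leq\tfrac18v\big(B(y,\rho/2)\cap\cC\big)\Big\},\qquad S=S'\cup(M\setminus\Omega),$$
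and let $b=d(\cdot,S)$ and $\mathsf m=v(\cC\cap\{b<\rho\})$. If $S$ is empty, Steps 1 and 2 are vacuous.

\emph{Step 1: the mass near $S$.} A shortest segment from a point of $M\setminus S$ to $S$ stays in the closure of $\Omega$, where $|Ric|\leq1$. So $\Delta b\leq C_0(n)$ on $\{b>\frac14\}$ in the sense of distributions. Let $\Lambda=C_0+\frac32$ and $\omega=\min\{1,(2b-1)_+\}e^{-\Lambda b}$. Testing the inequality against $\omega v$ gives
$$(\Lambda-C_0)\int\omega v\leq2v\{\tfrac12\leq b\leq1\}+\int\omega|\nabla\varphi|v .$$
By Young's inequality,
\begin{equation}\label{4.11}
\int_{\{b\geq1\}}e^{-\Lambda b}v\leq2\mathsf m+\Phi .
\end{equation}

\emph{Step 2: proof of (\ref{4.8}) and (\ref{4.9}).} Take a maximal $\rho$-separated subset of $S'$. The balls of radius $\rho/2$ around its points are disjoint, and the balls of radius $3\rho$ cover $\{d(\cdot,S')<2\rho\}$. Hence $\hat\sigma\{b<2\rho\}\leq\mathsf m/8$.

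If $b(z_x)\geq2\rho$, Lemma \ref{l2.1}(2) gives
$$\nu_x\{b<\rho\}\leq Ce^{-b(z_x)^2/C}\qquad\text{and}\qquad\int_{\{b\geq1\}}e^{-\Lambda b}d\nu_x\geq ce^{-\Lambda b(z_x)}.$$
So the first quantity is at most $\epsilon_\rho$ times the second, where $\epsilon_\rho$ depends only on $n,\rho$ and tends to $0$ as $\rho\to\infty$. We may also assume $\nu_x(M\setminus\Omega)\leq\epsilon_\rho$ for every $x\in M_{cyl}$. With (\ref{4.11}) we obtain
$$\mathsf m\leq\beta+\frac{\mathsf m}8+\epsilon_\rho(2\mathsf m+\Phi),\qquad\int_{M_{cyl}}\nu_x(M\setminus\Omega)\,d\sigma\leq\epsilon_\rho\Big(\frac{\mathsf m}8+2\mathsf m+\Phi\Big).$$
We fix $\rho$ so large that these inequalities imply $\mathsf m\leq2\beta+\Phi$ and (\ref{4.9}). We also take $\rho$ larger than the constant after Definition \ref{d3.1}. Since $\cC\setminus\Omega\subset S$, (\ref{4.8}) follows.

\emph{Step 3: proof of (\ref{4.10}).} Let $\rho_1=10^3n\rho$. By (\ref{4.11}) and $a\leq\delta$, the set $\{b<10\rho_1\}$ contributes at most $C\delta^2(\beta+\Phi)$ to $Q$. Let $\{y_j\}$ be a maximal $1$-separated subset of $\{b\geq10\rho_1\}$, and let $B_j=B(y_j,\rho_1)$. The balls $B(y_j,10\rho_1)$ lie in $\Omega$. So the balls $B(y_j,2\rho_1)$ have bounded overlap, and the local Poincar\'e inequality holds:
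$$\int_{B_j}(\sqrt v-\sqrt{v_j})^2\leq C\Phi_j,\qquad\Phi_j:=\int_{B(y_j,2\rho_1)}|\nabla\varphi|^2v .$$
Here $\sqrt{v_j}$ is the mean of $\sqrt v$ on $B_j$. Fix a small $c_1=c_1(n)$. If $\Phi_j\geq c_1v_j|B_j|$, then $v(B_j)\leq C\Phi_j$, and so $\int_{B(y_j,1)}a^2v\leq C\delta^2\Phi_j$.

Suppose now $\Phi_j<c_1v_j|B_j|$. By volume comparison, every ball $B(y,\rho/2)\subset B_j$ has $v$-mass at least $cv_j|B_j|$. Since $y\notin S'$, we get $\hat\sigma(B(y,3\rho))\geq cv_j|B_j|$. In particular some point of $M_{cyl}$ has its center near $y_j$, and its cylindrical chart covers $B_j$. We translate the chart so that $y_j\in\Sigma\times\{0\}$, and let $U=\Sigma\times B^{n-2}(2)$.

Let $\mathbf e_0=0$, and let $\mathbf e_1,\dots,\mathbf e_{n-2}$ be the standard basis. For each $\alpha$ choose a point of $\Sigma\times\{100n\rho\,\mathbf e_\alpha\}$. Let $A_\alpha$ be the set of $x\in M_{cyl}$ whose center is within $3\rho$ of that point. Then $\sigma(A_\alpha)\geq cv_j$, and $K_x\geq c$ on $U$ for $x\in A_\alpha$. Hence $v\geq cv_j$ on $U$, and there are $x_\alpha\in A_\alpha$ with
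$$v_j\int_U|D_{x_\alpha}|^2\leq C\int_Uev .$$
As $\varepsilon\to0$, the transition maps between cylindrical charts approach isometries of the cylinder. So $f_{x_\alpha}$ is as close as we wish to $|y-y_\alpha|^2/4+const$, for some $y_\alpha$ with $|y_\alpha-100n\rho\,\mathbf e_\alpha|\leq5\rho$. These tuples form a compact affinely independent family. Lemma \ref{l4.2} gives
$$\int_{B(y_j,1)}a^2v\leq2v_j\int_Ua^2+C\delta^2\Phi_j\leq C\vartheta\int_Ua_2^2v+C(n,\vartheta)\int_Uev+C\delta^2\Phi_j .$$
Summing over $j$ proves (\ref{4.10}).
\end{proof}

\begin{proposition}\label{p4.4}
There are $\delta,L,\varepsilon$, depending only on $n$, such that
$$\av{\int Jv}\geq\av{\,2\sigma(M_{cyl})+\int_{M\setminus M_{cyl}}\!\Big(\int\Gamma\,d\nu_x\Big)d\sigma-\frac\beta{25}-C\int ev\,}-C .$$
\end{proposition}
\begin{proof}
Insert (\ref{4.4}) and (\ref{4.8}) into (\ref{4.10}). Fix $\vartheta=\vartheta(n)$ so small that the resulting multiple of $[\![Q]\!]$ is absorbed. This gives
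$$[\![Q]\!]\leq C\delta[\![\beta+\Phi]\!]+C\av{\int ev}+C .$$
By (\ref{4.3}) and (\ref{4.8}), we can now fix $\delta$ and $L$, and then $\varepsilon$, so that
$$\av{\int\chi\ell v}\geq-\frac1{20}[\![\Phi]\!]-\frac1{50}[\![\beta+\Phi]\!]-C\av{\int ev}-C .$$
Recall that $v=\int K_xd\sigma$. We bound $\max\{\Gamma,2\chi\}$ from below by $2\chi$ for $x\in M_{cyl}$, and by $\Gamma$ for other $x$. By (\ref{4.9}),
$$\int\max\{\Gamma,2\chi\}v\geq2\sigma(M_{cyl})-\frac1{50}(\beta+\Phi)+\int_{M\setminus M_{cyl}}\!\Big(\int\Gamma\,d\nu_x\Big)d\sigma .$$
Now integrate (\ref{4.2}). The total coefficient of $[\![\Phi]\!]$ is $\frac16-\frac1{20}-\frac1{25}>0$.
\end{proof}

\section{Integral of curvature}\label{sec5}
We are ready to prove the inequality from which all our results follow.

\begin{theorem}\label{t5.1}
If $\cN_x(1)\geq-Y$ for $\sigma$-almost every $x$, then
$$\int\log r_x^{-2}\,d\sigma(x)\leq H^*-H(\sigma)+C(n,Y).$$
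\end{theorem}
\begin{proof}
Take $\varepsilon$ from Proposition \ref{p4.4} and $\eta<\varepsilon$ from Proposition \ref{p3.2}, and let $\tau_0=\eta^2$. For $\tau\leq\tau_0$ we split $\{x:\cN_x(1)\geq-Y\}$ into four measurable sets:
\begin{itemize}
\item $M_{reg}$, where $\tau\leq r_x^2$;
\item $M_{err}$, where $\tau>r_x^2$ and (\ref{3.2}) fails;
\item $M_{gain}$, where $\tau>r_x^2$, (\ref{3.2}) holds and $\int\Gamma\,d\nu_x\geq2+\frac1{20}$;
\item $M_{cyl}$, the rest.
\end{itemize}
By Proposition \ref{p3.2}, the points of $M_{cyl}$ are $\varepsilon$-cylindrical at scale $\tau$. Let
$$\mathcal E(\tau)=\int ev+\sigma(M_{err})+\int_{M_{reg}}\nu_x(\cC)\,d\sigma .$$
We claim that $[\![\mathcal E]\!]\leq C(n,Y)$, independently of $\tau_1$. For the first term, $\int ev=\iint|D_x|^2d\nu_xd\sigma$, so Lemma \ref{l2.1}(1) gives $[\![\int ev]\!]\leq4Y$. For the second, Markov's inequality gives
$$\sigma(M_{err})\leq\eta^{-1}\int\big(\cW_x(\eta\tau)-\cW_x(\tau/\eta)\big)d\sigma+\eta^{-1}\int ev,$$
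and $[\![\cW_x(\eta\tau)-\cW_x(\tau/\eta)]\!]\leq4Y\log\eta^{-1}$. For the third, recall that $\tau R\geq\frac12$ on $\cC$. By Lemma \ref{l2.1}(3),(4),
$$\nu_x(\cC)\leq2\tau\int\Big(R+\frac n2\Big)d\nu_x\leq2\tau\Big(R(x,0)+\frac n2\Big)\leq\frac{C\tau}{r_x^2}.$$
The integral of this over $\tau\leq r_x^2$ with respect to $d\tau/\tau$ is at most $C$. The claim follows.

Since $\beta\leq\sigma(M_{gain})+\mathcal E$ and $\frac1{25}<\frac1{20}$, Proposition \ref{p4.4} yields
$$\av{\int Jv}\geq2[\![\sigma(M_{cyl})+\sigma(M_{gain})]\!]-C[\![\mathcal E]\!]-C\geq2[\![\sigma\{r_x^2<\tau\}]\!]-C(n,Y).$$
Let $\tau_1\to0$. Then $[\![\sigma\{r_x^2<\tau\}]\!]$ increases to $\int\log_+(\tau_0/r_x^2)\,d\sigma$, and Proposition \ref{p2.4} completes the proof.
\end{proof}

Let $B\subset M$ be a precompact open set on which $\cN_x(1)\geq-Y$. For $N>1$, apply Theorem \ref{t5.1} to
$$\psi=I^{-1}\min\{r_x^{-2},N\}\mathbf 1_B,\qquad I=\int_B\min\{r_x^{-2},N\}\,dV_{g(0)}.$$
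Then $H(\sigma)\geq\log I-\int\log r_x^{-2}d\sigma$, and the last integral is finite by Theorem \ref{t5.1} whenever $H^*<\infty$. Hence
\begin{equation}\label{5.1}
\int_B\min\{r_x^{-2},N\}\,dV_{g(0)}\leq C(n,Y)\,e^{H^*}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorems \ref{t1.1} and \ref{t1.3}}]
Translate and rescale so that the ball is $B=B_0(x_0,1)$ at time $0$. This is possible for every $r$ on a shrinker, because its flow is ancient. By Lemma \ref{l2.1}(1), on $B$ we have $\cN_x(1)\geq\boldsymbol{\mu}_0$ in the first case and $\cN_x(1)\geq-Y-C$ in the second. Let $d=d(z_{x_0},\cdot)$ at time $-\tau\geq-\frac12$. Lemma \ref{l2.1}(2) gives $\int d^2v\leq C$. For large $\Lambda=\Lambda(n)$, Lemma \ref{l2.1}(5) gives $\int e^{-\Lambda d^2}\leq C$. By Jensen's inequality,
$$H(\tau)\leq\Lambda\int d^2v+\log\int e^{-\Lambda d^2}\leq C .$$
So $H^*\leq C$. Let $N\to\infty$ in (\ref{5.1}), use $r_{Rm}\geq\varepsilon_0r_x$, and scale back.
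\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t1.4}}]
It suffices to consider $t_0\in[T/2,T)$. We translate $t_0$ to $0$ and rescale the length $\sqrt T/2$ to $1$. By Perelman's monotonicity, $\cN_x(1)\geq-Y$ on $M$, where $Y$ depends only on $g(0)$ and $T$. Moreover $e^{H(\tau)}$ is at most the volume of $M$, which is bounded on $[0,T)$ because $R$ is bounded below. So (\ref{5.1}) with $B=M$ bounds $\int_Mr_{Rm}^{-2}(\cdot,t_0)\,dV$ independently of $t_0$. The remaining assertions follow from $\frac d{dt}|M|_{g(t)}=-\int_MR$ and Chebyshev's inequality.
\end{proof}

\begin{remark}
For $n=3$, Topping's diameter estimate \cite{T} turns Theorem \ref{t1.4} into a uniform diameter bound. This gives another proof of the theorem of Fang-Li \cite{FL} on Perelman's conjecture.
\end{remark}

\section{Asymptotic volume ratio}\label{sec6}
Let $(M^n,g,f,p)$ be a non-compact shrinker, and let $X(r)=\int_{\{2\sqrt f<r\}}R$. We recall the following facts.

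\begin{lemma}[\cite{CZ,CLY2,HM}, see {\cite[Section 2]{WW}}]\label{l6.1}
We have $d(p,\cdot)-5n\leq2\sqrt f\leq d(p,\cdot)+\sqrt{2n}$, and for $r>0$,
\begin{equation}\label{6.1}
\frac{V(r)}{r^n}-\boldsymbol{A}\omega_n=\frac{4X(r)}{r^{n+2}}+\int_r^\infty\frac{2X(s)}{s^{n+1}}\Big(1-\frac{2(n+2)}{s^2}\Big)ds .
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem \ref{t1.2}}]
(1) By Lemma \ref{l6.1} and Theorem \ref{t1.1}, $0\leq X(s)\leq Cs^{n-2}$ for $s\geq1$. So for $r\geq\sqrt{2(n+2)}$, the right side of (\ref{6.1}) lies between $0$ and $Cr^{-2}$. If $\boldsymbol{A}=0$, this gives $V(r)\leq Cr^{n-2}$, and Lemma \ref{l6.1} converts this into the bound for balls.

(2) On a non-flat shrinker, Chow-Lu-Yang \cite{CLY1} proved that $R\geq c/(1+f)$ for some $c>0$ depending on $M$. If $\boldsymbol{A}>0$, it follows that $X(s)\geq c's^{n-2}$ for large $s$. Then (\ref{6.1}) gives $V(r)-\boldsymbol{A}\omega_nr^n\geq c''r^{n-2}$ for large $r$. The upper bounds were proved above.

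(3) On a compact shrinker, integrating the trace of (\ref{1.1}) gives $\frac n2|M|=\int_MR$. Apply Theorem \ref{t1.1} with $r=2\operatorname{diam}(M)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{B2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. {\bf 233}(2023), 1121-1277.

\bibitem{B3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem{BE} J.-P. Bourguignon and J.-P. Ezin, \emph{Scalar curvature functions in a conformal class of metrics and conformal transformations}, Trans. Amer. Math. Soc. {\bf 301}(1987), 723-736.

\bibitem{CZ} H.-D. Cao and D. Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differ. Geom. {\bf 85}(2010), 175-186.

\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. {\bf 193}(2021), 407-538.

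\bibitem{CLY1} B. Chow, P. Lu and B. Yang, \emph{Lower bounds for the scalar curvatures of noncompact gradient Ricci solitons}, C. R. Acad. Sci. Paris, Ser. I {\bf 349}(2011), 1265-1267.

\bibitem{CLY2} B. Chow, P. Lu and B. Yang, \emph{A necessary and sufficient condition for Ricci shrinkers to have positive AVR}, Proc. Amer. Math. Soc. {\bf 140}(2012), 2179-2181.

\bibitem{FL} H. Fang and Y. Li, \emph{Singular sets in noncollapsed Ricci flow limit spaces}, arXiv preprint (2025).

\bibitem{G} P. Gianniotis, \emph{Diameter bounds in 3d Type I Ricci flows}, arXiv preprint (2025).

\bibitem{GL} P. Gianniotis and K. Leskas, \emph{$L^1$ curvature bounds for Type I Ricci flows}, arXiv preprint (2025).

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory {\bf 51}(2005), 1261-1282.

\bibitem{HM} R. Haslhofer and R. M\"uller, \emph{A compactness theorem for complete Ricci shrinkers}, Geom. Funct. Anal. {\bf 21}(2011), 1091-1116.

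\bibitem{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\varepsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. {\bf 67}(2014), 1543-1561.

\bibitem{JN} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. {\bf 193}(2021), 107-222.

\bibitem{LW} Y. Li and B. Wang, \emph{Heat kernel on Ricci shrinkers}, Calc. Var. Partial Differential Equations {\bf 59}(2020), 194.

\bibitem{LW2} Y. Li and B. Wang, \emph{Heat kernel on Ricci shrinkers (II)}, Acta Math. Sci. {\bf 44}(2024); arXiv:2301.08430.

\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. {\bf 185}(2017), 131-227.

\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

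\bibitem{T} P. Topping, \emph{Diameter control under Ricci flow}, Comm. Anal. Geom. {\bf 13}(2005), 1039-1055.

\bibitem{Wa} P. Walczak, \emph{An integral formula for a Riemannian manifold with two orthogonal complementary distributions}, Colloq. Math. {\bf 58}(1990), 243-252.

\bibitem{WW} J. Wang and Y. Wang, \emph{Rigidity and $\varepsilon$-regularity theorems of Ricci shrinkers}, arXiv preprint (2023).

\bibitem{Z} J. Zhang, \emph{Some uniform estimates for K\"ahler-Ricci shrinkers}, arXiv:2608.30779.
\end{thebibliography}
\end{document}
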